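\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\Kw}{\mathcal K_\omega}
\newcommand{\Zw}{\mathbb Z_\omega}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}

\title[Almost representations without stabilization]{On the classification of almost representations without stabilization}
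\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a complete invariant for almost representations in the operator norm, with no auxiliary direct summand and no fullness assumption. Let $\G$ be a countable nilpotent or virtually abelian group or, more generally, an amenable group whose unitary representations generate $C^*$-algebras satisfying the UCT. Two asymptotic representations of $\G$ are asymptotically conjugate if and only if they assign asymptotically equal eigenvalues to each self-adjoint matrix over $\C\G$ and their limits have the same $K$-theory with finite coefficients. This follows from a uniqueness theorem for non-full $*$-homomorphisms from nuclear $C^*$-algebras into matrix ultraproducts. As an application, we find the complete obstruction to perturbing any number of almost commuting unitary or Hermitian matrices to commuting ones.
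\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\G$ is a countable discrete group and matrices carry the operator norm. For a finite set $S\subset\G$ and $\delta>0$, an \emph{$(S,\delta)$-representation}, or informally an almost representation, is a unital map $\rho:\G\to U(k)$ with $\|\rho(ab)-\rho(a)\rho(b)\|<\delta$ for $a,b\in S$. An \emph{asymptotic representation} is a sequence of unital maps $\rho_n:\G\to U(k_n)$ for which this defect tends to zero for each pair $a,b$. We call two asymptotic representations of the same dimensions \emph{equivalent} if there are $u_n\in U(k_n)$ with
\[
\lim_{n\to\infty}\|u_n\rho_n(g)u_n^*-\rho_n'(g)\|=0,\qquad g\in\G .
\]
The examples of Kazhdan \cite{Kaz} and Voiculescu \cite{Voi83} raise a basic problem: decide when two asymptotic representations are equivalent and, in particular, when one is equivalent to a sequence of genuine representations.

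For amenable groups this problem has been solved up to the addition of a common direct summand. Dadarlat and Glebe \cite{DG} showed, for torsion-free $\G$, that the $K$-theory classes of the associated vector bundles on compact subsets of $B\G$ are a complete invariant for this stable equivalence. Related theorems for larger classes of groups are due to Weinberger, Wu and Yu \cite{WWY} and to Willett \cite{Wil}, and Zhang \cite{Zha} has bounded the dimension of the summand. Much information is lost in stabilizing. For instance, all representations of $\Z^d$ of a given dimension are stably equivalent. Moreover, some asymptotic representations of $\Z^3$ have vanishing topological invariants and still cannot be perturbed to representations \cite{Dav,GL}.

The known results without stabilization are of two kinds. Those of the first kind require low dimension. They include Lin's theorem on two Hermitian matrices \cite{Lin97}, the results of Gong and Lin \cite{GL}, Eilers, Loring and Pedersen \cite{ELP} and Enders and Shulman \cite{ES} on two-dimensional spaces, and the classification of maps from certain one-dimensional domains by the Cuntz semigroup \cite{CE,Rob}. Those of the second kind require \emph{fullness}: every nonzero element of the domain must be sent to matrices whose numerical rank is proportional to the dimension. Following work of Lin \cite{Lin17} and Schafhauser \cite{Sch2}, Hua and White \cite{HW} proved that full nuclear maps from an exact $C^*$-algebra satisfying the universal coefficient theorem (UCT) into a matrix ultraproduct are classified by the trace and total $K$-theory. Without fullness these invariants are incomplete, already for $\Z^3$; see Example~\ref{ex:spec}.

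In this paper we remove both restrictions. Fix a free ultrafilter $\omega$ on $\N$ and let $Q=\prod_\omega M_{k_n}$ be the norm ultraproduct. For Hermitian matrices of the same size put
\[
d_{\rm sp}(x,y)=\max_j|\lambda_j(x)-\lambda_j(y)|,
\]
where the eigenvalues are listed in decreasing order with multiplicity. By Weyl's inequality this is the distance between the unitary orbits of $x$ and $y$. We call unital $*$-homomorphisms $\f,\psi:A\to Q$ \emph{isospectral} if $\f(h)$ and $\psi(h)$ are unitarily equivalent for every $l$ and every self-adjoint $h\in M_l(A)$. Equivalently, Hermitian lifts $(x_n)$ of $\f(h)$ and $(y_n)$ of $\psi(h)$ satisfy $\lim_\omega d_{\rm sp}(x_n,y_n)=0$. This is a concrete way of saying that $\f$ and $\psi$ agree on the Cuntz semigroup. Isospectral maps have the same kernel.

\begin{theorem}\label{thm:main}
Let $A$ be a separable unital nuclear $C^*$-algebra and let $\f,\psi:A\to Q$ be unital $*$-homomorphisms. Assume that the image of $\f(A)$ in every quotient of $Q$ satisfies the UCT; this is the case if all quotients of $A$ do. Then $\f$ and $\psi$ are unitarily equivalent if and only if
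\begin{enumerate}
\item they are isospectral, and
\item they induce the same map
\[
K_0(A/\ker\f;\Z/m)\to K_0(Q;\Z/m)=\Z/m
\]
for every $m\ge2$.
\end{enumerate}
If $K_1(A/\ker\f)$ is torsion-free, then \textup{(2)} follows from \textup{(1)}.
\end{theorem}

Thus, apart from torsion, if each self-adjoint matrix over $A$ can be conjugated separately, then a single unitary conjugates all of them. For full maps, condition (1) reduces to agreement on the trace and on $K_0$, and one recovers the nuclear case of \cite[Corollary C]{HW}.

No separable nuclear $C^*$-algebra is known to fail the UCT. All quotients of $A$ satisfy it if $A$ is of type I. The same is true if $A=C^*(\G)$ with $\G$ nilpotent, as we check in the appendix.

An asymptotic representation $(\rho_n)$ induces a unital $*$-homomorphism $\rho_\omega:C^*(\G)\to Q$. For a self-adjoint $h\in M_l(\C\G)$ we write $\rho_n(h)$ for the Hermitian part of the matrix obtained by applying the linear extension of $\rho_n$ to the entries of $h$.

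\begin{corollary}\label{cor:groups}
Let $\G$ be a countable amenable group such that all quotients of $C^*(\G)$ satisfy the UCT. For example, $\G$ may be nilpotent or virtually abelian.
\begin{enumerate}
\item Two asymptotic representations $\rho_n,\rho'_n:\G\to U(k_n)$ are equivalent if and only if $d_{\rm sp}(\rho_n(h),\rho_n'(h))\to0$ for every self-adjoint matrix $h$ over $\C\G$, and $\rho_\omega,\rho'_\omega$ agree on $K_0(C^*(\G)/\ker\rho_\omega;\Z/m)$ for all $\omega$ and $m$.
\item Given a finite set $F\subset\G$ and $\ep>0$, there are $N\in\N$, $\delta>0$, a finite set $S\subset \G$ and a finite set $\mathcal H$ of self-adjoint matrices over $\C\G$ with the following property. If $k$ is arbitrary and $\rho,\rho':\G\to U(k)$ are $(S,\delta)$-representations with $d_{\rm sp}(\rho(h),\rho'(h))<\delta$ for $h\in\mathcal H$, then some $u\in U(Nk)$ satisfies
\[
\|u\rho(g)^{\oplus N}u^*-\rho'(g)^{\oplus N}\|<\ep,\qquad g\in F .
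\]
\end{enumerate}
\end{corollary}

For commutative algebras we can also describe the invariants of genuine representations, and this decides when a perturbation exists. Let $X$ be a compact metrizable space. For a self-adjoint $h\in M_l(C(X))$, let $h^\Delta\in M_l(C(X))$ be given by
\[
h^\Delta(x)=\diag\big(\lambda_1(h(x)),\dots,\lambda_l(h(x))\big).
\]
Let $\widetilde K^0(X;\Z/m)$ be the group of classes in $K_0(C(X);\Z/m)$ that vanish at every point of $X$.

\begin{theorem}\label{thm:comm}
A unital injective $*$-homomorphism $\f:C(X)\to Q$ lifts to a sequence of representations $C(X)\to M_{k_n}$ if and only if
\begin{enumerate}
\item $\f(h)$ is unitarily equivalent to $\f(h^\Delta)$ for every self-adjoint matrix $h$ over $C(X)$, and
\item $\f_*$ vanishes on $\widetilde K^0(X;\Z/m)$ for every $m\ge 2$.
\end{enumerate}
\end{theorem}

A bounded sequence of asymptotically commuting $d$-tuples of unitary or Hermitian matrices defines such a map, with $X\subset\T^d$ or $X\subset\R^d$ the joint spectrum in $Q$. Theorem~\ref{thm:comm} therefore gives, for every $d$, the complete obstruction to approximating these tuples by commuting ones. Neither condition can be dropped; see Section~\ref{sec:ex}.

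The idea of the proof of Theorem~\ref{thm:main} is as follows. Different elements of $A$ may be sent to matrices whose numerical ranks grow like $k_n$, like $\sqrt{k_n}$, like $\log k_n$, and so on. These rates, which we call scales, filter $A$ by a chain of ideals, and the chain may be continuous. We show that $\f$ splits as an exact direct sum at any scale. For this we apply at every scale the extension argument that Schafhauser \cite{Sch1} introduced at the scale $k_n$. Isospectrality then lets us split off a common summand of $\f$ and $\psi$ at a given scale, in such a way that the parts lying above it have equal $K$-theory. For a given tolerance only finitely many scales matter. The common summand at one of them is so much larger than what lies below it that it can serve as the auxiliary summand in a stable uniqueness theorem. In this way the two maps supply their own stabilization.

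Sections~\ref{sec:scales}--\ref{sec:cut} develop these tools, Section~\ref{sec:proof} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:groups}, and Section~\ref{sec:comm} proves Theorem~\ref{thm:comm}. The arguments use compactness and give no rates. We do not determine the range of the invariant for general $A$, and we do not know how to remove the UCT hypothesis.

\section{Ranks and scales in matrix ultraproducts}\label{sec:scales}

From now on $A$ is a separable unital nuclear $C^*$-algebra. Homomorphisms are $*$-homomorphisms, not necessarily unital, and ideals are closed and two-sided. We abbreviate (unital) completely positive to (u)cp.

We use the following diagonal argument, Kirchberg's \emph{$\ep$-test} \cite[Lemma A.1]{Kir}. Let $X_n$ be sets and let $f_n^{j}:X_n\to[0,\infty)$, $j\in\N$, be functions. Suppose that for every $N$ some $(x_n)\in\prod X_n$ satisfies $\lim_\omega f_n^j(x_n)<1/N$ for $j\le N$. Then some $(x_n)$ satisfies $\lim_\omega f^j_n(x_n)=0$ for all $j$.

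Let $\Kw$ be the norm ultrapower of the compact operators $\K$, and let $\Zw$ be the ultrapower of the ordered group $\Z$. A projection $p\in\Kw$ lifts to a sequence of finite rank projections, so it has a rank $\rk p\in\Zw$. Its corner $p\Kw p$ is a matrix ultraproduct, and we regard $Q$ as such a corner. Projections of equal rank are conjugate by a unitary in the unitization of $\Kw$.

We identify $M_l(\Kw)$ with $\Kw$ in order to form direct sums. For homomorphisms $\f,\psi:A\to\Kw$ we write $\f\cong\psi$ if they are conjugate by a unitary in the unitization. We write $\f\approx_{F,\ep}\psi$ if some such unitary $u$ satisfies $\|u\f(a)u^*-\psi(a)\|<\ep$ for $a\in F$. If a projection $q$ commutes with $\f(A)$, then $q\f$ denotes the homomorphism $a\mapsto q\f(a)$.

\begin{definition}
A \emph{scale} is an element $s>0$ of $\Zw$. For $r\in\Zw$ write $r=O(s)$ if $|r|\le Ns$ for some $N\in\N$, and $r\ll s$ if $N|r|<s$ for all $N\in\N$. A scale $s$ is \emph{infinite} if $1\ll s$.

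Let $I_s$ be the closure of the set of elements of $\Kw$ that have a lift of rank $O(s)$. Let $I_s^-$ be the set of elements that have a lift of rank $\ll s$. For a homomorphism $\f:A\to\Kw$ put
\[
J_s(\f)=\f^{-1}(I_s),\qquad J_s^-(\f)=\f^{-1}(I_s^-).
\]
\end{definition}

An element $(x_n)$ belongs to $I_s^-$ exactly when
\[
\lim_\omega\ \inf_{y}\big(\|x_n-y\|+\rk(y)/s_n\big)=0 .
\]
So $I_s^-$ is closed, and membership in $I_s^-$ is a condition to which the $\ep$-test applies. We have $I_1^-=0$, and $I_r\subset I_s^-\subset I_s$ when $r\ll s$. The $\ep$-test gives the following two facts.
\begin{enumerate}
\item[(F1)] Every separable subset of $I_s^-$ lies in $p\Kw p$ for some projection $p\in I_s^-$. The same holds with $\Kw$ in place of $I_s^-$.
\item[(F2)] If $r,t_1,t_2,\dots$ are scales with $r\ll t_j$ for all $j$, then there is a scale $t$ with $r\ll t\ll t_j$ for all $j$.
\end{enumerate}

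Let $x\in\Kw$ be positive, with a fixed positive lift $(x_n)$. For $c>0$ let $p_c(x)$ be the projection represented by $(\chi_{(c,\infty)}(x_n))$. It lies in the hereditary subalgebra generated by $x$. It satisfies $p_c(x)xp_c(x)\ge c\,p_c(x)$ and $\|x-xp_c(x)\|\le c$. Hence, for any ideal $I$ of $\Kw$,
\begin{equation}\label{eq:sp}
p_c(x)\notin I\ \text{ if }\ c<\|x+I\|,\qquad p_c(x)\in I\ \text{ if }\ c>\|x+I\| .
\end{equation}

\begin{lemma}\label{lem:gap}
For every homomorphism $\f:A\to\Kw$ and every scale $s$, there is $t_0\gg s$ such that $J_t^-(\f)=J_s(\f)$ whenever $s\ll t\le t_0$.
\end{lemma}

\begin{proof}
Let $(a_j)$ be dense in $A_+$. For rational $c$ with $0<c<\|\f(a_j)+I_s\|$, the projection $p_c(\f(a_j))$ has rank $\gg s$. By (F2) there is $t_0\gg s$ such that all these ranks are $\gg t_0$. If $s\ll t\le t_0$, then $\|\f(a_j)+I_t^-\|=\|\f(a_j)+I_s\|$ for all $j$, by \eqref{eq:sp}.
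\end{proof}

We use $K_*(B;\Z/m)=K_*(B\otimes\mathcal O_{m+1})$. By (F1), $\Kw$ and $I_s^-$ are directed unions of matrix ultraproducts. Therefore their $K_1$-groups vanish, $K_0(\Kw)=\Zw$, and
\[
K_0(I_s^-)=\{r\in\Zw:r\ll s\},
\]
which is a pure subgroup of $\Zw$. If $s$ is infinite, then $K_0(I_s^-;\Z/m)=K_0(\Kw;\Z/m)=\Z/m$, and the odd groups with finite coefficients vanish. We say that two homomorphisms $B\to\Kw$ have the \emph{same $K$-theory on $B$} if they agree on $K_0(B)$ and on all the groups $K_0(B;\Z/m)$.

These maps can be computed coordinatewise. Let $B$ be separable, unital and nuclear. Represent a class $x$ in $K_0(B)$ or $K_0(B;\Z/m)$ by a fixed difference of projections. A sufficiently multiplicative ucp map $\alpha$ from $B$ to a matrix algebra sends these projections to almost projections, and so defines $\alpha_\sharp(x)$ in $\Z$ or $\Z/m$. This quantity is additive under direct sums. By the Choi--Effros theorem, a homomorphism $\f:B\to\Kw$ lifts to ucp maps $\f_n$ into finite-dimensional corners of $\K$, and then
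\begin{equation}\label{eq:sharp}
\f_*(x)=\big((\f_n)_\sharp(x)\big)_n .
\end{equation}

\begin{lemma}\label{lem:pure}
Every pure extension $0\to K_0(I_s^-)\to M\to H\to0$ of abelian groups with $H$ countable splits.
\end{lemma}

\begin{proof}
Let $c:H\times H\to K_0(I_s^-)$ be a cocycle for the extension. We need elements $g(h)\ll s$ with $g(h)+g(h')-g(h+h')=c(h,h')$. By purity these equations can be solved on every finitely generated subgroup of $H$. Now apply the $\ep$-test with $X_n=\Z^H$.
\end{proof}

The next lemma says that a small discrepancy in $K$-theory can be corrected by summands of small rank.

\begin{lemma}\label{lem:correct}
Let $B$ be a quotient of $A$, let $s$ be an infinite scale, and let $\f,\psi:B\to\Kw$ be homomorphisms with $\f_*(x)-\psi_*(x)\ll s$ for all $x\in K_0(B)$. Then there are homomorphisms $\alpha,\beta:B\to I_s^-$ such that $\f\oplus\alpha$ and $\psi\oplus\beta$ have the same $K$-theory on $B$.
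\end{lemma}

\begin{proof}
Fix a finite set $P$ of classes in $K_0(B)$ and in the groups $K_0(B;\Z/m)$. Fix also a finite set $G\subset B$ and $\delta>0$ such that $\alpha_\sharp$ is defined on $P$ whenever $\alpha$ is $\delta$-multiplicative on $G$. Let $L$ be the set of vectors
\[
\big(\beta_\sharp(x)-\alpha_\sharp(x)\big)_{x\in P},
\]
where $\alpha,\beta$ range over the ucp maps into matrix algebras, possibly of size zero, that are $\delta$-multiplicative on $G$.

Direct sums and the exchange of $\alpha$ with $\beta$ show that $L$ is a subgroup of a group $\Z^a\times T$ with $T$ finite. Let $|y|$ be the Euclidean norm of the $\Z^a$-component of $y$. Choose pairs $(\alpha,\beta)$ that realize the torsion elements of $L$ and a basis of a free complement. Taking direct sums of these, we find a constant $C$ such that every $y\in L$ is realized by maps of dimension at most $C(1+|y|)$.

For $\omega$-almost all $n$, the vector $y_n=\big((\f_n)_\sharp(x)-(\psi_n)_\sharp(x)\big)_{x\in P}$ lies in $L$. By hypothesis $\lim_\omega(1+|y_n|)/s_n=0$. So we obtain maps $\alpha_n,\beta_n$ of dimension $\ll s$ that are $\delta$-multiplicative on $G$ and have the required effect on $P$. The $K$-groups of $B$ are countable, so the $\ep$-test and \eqref{eq:sharp} finish the proof.
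\end{proof}

\section{Absorption and stable uniqueness}\label{sec:abs}

We begin with a form of Voiculescu's theorem. The proof is the usual excision argument; compare \cite{Arv,EK}.

\begin{lemma}\label{lem:abs}
Let $\theta:A\to\Kw$ be a homomorphism, let $I=I_s^-$, and let $J=J_s^-(\theta)$. For every cp map $\kappa:A\to I$ that vanishes on $J$, there is $w\in I$ such that
\[
w=\theta(1)w,\qquad w^*\theta(a)w=\kappa(a)\quad(a\in A).
\]
If $\kappa$ is a homomorphism, then $\theta\cong\kappa\oplus\theta'$ for some homomorphism $\theta'$.
\end{lemma}

\begin{proof}
Call a cp map $\kappa:A\to I$ \emph{realizable} if, for every projection $p\in I$, there is such a $w$ with $pw=0$. By the $\ep$-test, point-norm limits of realizable maps are realizable.

Sums of realizable maps are realizable. Indeed, having chosen $w_1$, use (F1) to choose $w_2$ with $w_2^*\theta(A)w_1=0$, and take $w_1+w_2$. If $\kappa$ is realizable, $c_i\in A$ and $d_i\in I$, then so is
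\[
a\mapsto\sum_{i,j}d_i^*\kappa(c_i^*ac_j)d_j .
\]
Here one takes $\sum_j\theta(c_j)wd_j$, with $w$ chosen so that $p\theta(A)w=0$.

Let $f$ be a pure state of $A/J$ and let $q\in I$ be a projection. We show that $a\mapsto f(a)q$ is realizable. Let $F$ be a finite set of contractions in $A$ and let $0<\ep<1$. By excision \cite{AAP} there is a positive contraction $e\in A$ with $\|e+J\|=1$ and $\|eae-f(a)e^2+J\|<\ep$ for $a\in F$. Enlarge $p$ so that it acts as a unit on $\theta(J)$. The projection $p'=p_{1-\ep}(\theta(e))$ is not in $I$, so $\rk p'\ge\rk p+\rk q$. Counting dimensions coordinatewise, we find $w$ with
\[
w^*w=q,\qquad ww^*\le p',\qquad pw=0 .
\]
Then $\theta(J)w=0$ and $\|\theta(e)w-w\|\le\ep$. Hence $\|w^*\theta(a)w-f(a)q\|\le5\ep$ for $a\in F$, and the $\ep$-test applies.

By Kadison's transitivity theorem, it follows that the map
\begin{equation}\label{eq:elem}
a\mapsto\sum_{i,j}\langle\pi(a)\xi_j,\xi_i\rangle\, d_i^*d_j
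\end{equation}
is realizable for every irreducible representation $\pi$ of $A/J$, all vectors $\xi_1,\dots,\xi_l$ and all $d_1,\dots,d_l\in I$. Since $A/J$ is nuclear, the given map $\kappa$ is a limit of compositions of cp maps $A/J\to M_l\to I$. The second map in such a composition is a finite sum of maps $(x_{ij})\mapsto\sum x_{ij}d_i^*d_j$. The first corresponds to a positive functional on $M_l(A/J)$. By the Krein--Milman theorem it is therefore a limit of finite sums of maps $a\mapsto(\langle\pi(a)\xi_j,\xi_i\rangle)_{i,j}$ with $\pi$ irreducible. So $\kappa$ is a limit of sums of maps \eqref{eq:elem}, and is realizable.

If $\kappa$ is multiplicative, then $w$ is a partial isometry and $y=\theta(a)w-w\kappa(a)$ satisfies $y^*y=0$. This gives the last assertion.
\end{proof}

For a finite set $G\subset A$ and $\eta>0$, call two ideals $J,J'$ of $A$ \emph{$(G,\eta)$-close} if $\big|\,\|a+J\|-\|a+J'\|\,\big|\le\eta$ for all $a\in G$. The following continuity property of nuclear algebras is familiar from \cite{KP}.

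\begin{lemma}\label{lem:close}
For every finite set $F\subset A$ and $\delta>0$ there are $G$ and $\eta$ with the following property. If $J,J'$ are $(G,\eta)$-close proper ideals, then there is a ucp map $T:A/J'\to A/J$ with $\|T(a+J')-(a+J)\|<\delta$ for $a\in F$.
\end{lemma}

\begin{proof}
Otherwise there are proper ideals $J_n,J_n'$ that admit no such map and satisfy $\|a+J_n\|-\|a+J_n'\|\to0$ for all $a\in A$. Put $J=\{a:\lim_\omega\|a+J_n\|=0\}$. Then $A/J$ embeds unitally in both $\prod_\omega A/J_n$ and $\prod_\omega A/J_n'$. By nuclearity there are ucp maps $\alpha:A/J\to M_l$ and $\beta:M_l\to A$ with
\[
\|\beta\alpha(a+J)-a+J\|<\delta,\qquad a\in F.
\]

Consider the states of $M_l(A/J)$ of the form $\lim_\omega f_n$, with $f_n$ a state of $M_l(A/J_n')$. They form a convex set, which is weak$^*$ closed by the $\ep$-test. The norm of each positive element is attained on this set. By the Hahn--Banach theorem the set contains every state.

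Passing from positive functionals to cp maps, we get cp maps $\alpha_n:A/J_n'\to M_l$ with $\lim_\omega\alpha_n(a+J_n')=\alpha(a+J)$ for all $a$. After conjugating by $\alpha_n(1)^{-1/2}$ we may assume that they are unital. For $\omega$-almost all $n$ the map $x\mapsto\beta\alpha_n(x)+J_n$ has the required property, a contradiction.
\end{proof}

In the next stable uniqueness statement, the auxiliary summand need only be large on a quotient close to the one through which the two maps factor.

\begin{proposition}\label{prop:stable}
For every finite set $F\subset A$ and $\ep>0$ there are $G$ and $\eta$ with the following property. Let $J,J'$ be $(G,\eta)$-close proper ideals such that $A/J$ satisfies the UCT, and let $s$ be an infinite scale. Let $\theta:A\to\Kw$ be a homomorphism with $J_s^-(\theta)=J'$. Let $\alpha,\beta:A\to I_s^-$ be homomorphisms that vanish on $J$ and have the same $K$-theory on $A/J$. Then
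\[
\alpha\oplus\theta\approx_{F,\ep}\beta\oplus\theta .
\]
\end{proposition}

\begin{proof}
We may assume that $F=F^*$ consists of unitaries. Choose $0<\delta<1$ with $7\sqrt\delta<\ep$, and take $G$, $\eta$ and $T$ from Lemma~\ref{lem:close}. Put $I=I_s^-$ and $B=A/J$.

The total $K$-theory of $I$ injects into that of $\Kw$, and the total $K$-theory of $B$ is countable. So $\alpha$ and $\beta$ agree on total $K$-theory as maps from $B$ into some separable subalgebra $C\subset I$. By the universal multicoefficient theorem \cite{DL}, the class $[\alpha]-[\beta]\in KK(B,C)$ lies in $\operatorname{Pext}(K_*(B),K_{*+1}(C))$. Its image in $\operatorname{Ext}(K_*(B),K_{*+1}(I))$ is zero by Lemma~\ref{lem:pure}. A splitting involves only countably many elements and relations. After enlarging $C$ we therefore have $[\alpha]=[\beta]$ in $KK(B,C)$. By (F1) we may also assume that $C$ has a unit $e\in I$.

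By the stable uniqueness theorem of Dadarlat and Eilers \cite[Section 3]{DE}, there are a homomorphism $\gamma:B\to\mathcal L(\ell^2(C))$ and a unitary $u=1+z$, with $z$ a compact operator on $C\oplus\ell^2(C)$, such that
\[
\|u\hat\alpha(a)-\hat\beta(a)u\|<\delta\quad(a\in F),\qquad\text{where }\hat\alpha=\alpha\oplus\gamma,\ \hat\beta=\beta\oplus\gamma .
\]
Perturbing $u$, we may assume that $z$ is a finite matrix over $C$. Let $P$ be the projection onto the first $l$ coordinates of $\ell^2(C)$, and put $\hat P=e\oplus P$. For large $l$ we have $z=\hat Pz\hat P$ and
\[
\|(1-\hat P)\hat\beta(a)z\|<\delta,\qquad\|(1-\hat P)\hat\alpha(a)z^*\|<\delta\qquad(a\in F).
\]

The map $\kappa(a)=P\gamma(T(a+J'))P$ is cp, vanishes on $J'$, and takes values in $M_l(C)\subset I$. Let $w_0$ realize it as in Lemma~\ref{lem:abs}. Choose $w_1$ with $\theta(1)w_1=0$ and $w_1^*w_1=P-\kappa(1)$. Put $W=e\oplus(w_0+w_1)$, $\alpha'=\alpha\oplus\theta$ and $\beta'=\beta\oplus\theta$. Then $W^*W=\hat P$. Moreover, $W^*\beta'(a)W$ is within $\delta$ of $\hat P\hat\beta(a)\hat P$ for $a\in F$, and the two are equal for $a=1$.

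For $a\in F$ put $y=\beta'(a)Wz-W\hat P\hat\beta(a)z$. Expanding, and using $\|z\|\le2$, we see that $y^*y$ is within $8\delta$ of
\[
z^*\hat\beta(a)^*(1-\hat P)\hat\beta(a)z .
\]
Hence $\|y\|\le3\sqrt\delta$. In the same way $\|zW^*\alpha'(a)-z\hat\alpha(a)\hat PW^*\|\le3\sqrt\delta$. The element $U=1+WzW^*$ is unitary, and
\[
U\alpha'(a)-\beta'(a)U=\big((\alpha(a)-\beta(a))\oplus0\big)+WzW^*\alpha'(a)-\beta'(a)WzW^* .
\]
The right side is within $6\sqrt\delta$ of $W\hat P\big(u\hat\alpha(a)-\hat\beta(a)u\big)\hat PW^*$. So its norm is less than $\ep$.
\end{proof}

\section{Splitting homomorphisms at a scale}\label{sec:cut}

The next proposition provides exactly commuting projections. Its proof follows the method of \cite{Sch1}, together with the relation between pure extensions and quasidiagonality studied in \cite{Sal,BD}.

We use the Elliott--Kucerovsky theorem in the following form \cite{EK,Gab}. Let $0\to D\to E\to B\to0$ be an extension of separable $C^*$-algebras with $D$ stable and $B$ nuclear, and let $\tilde E$ be $E$ with a new unit adjoined. Suppose that for every positive $x\in\tilde E\setminus D$ the algebra $\overline{xDx}$ contains a stable subalgebra that is full in $D$. Then the extension is absorbing.

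\begin{proposition}\label{prop:cut}
Let $I=I_s^-$. Let $E\subset\Kw$ be a separable $C^*$-subalgebra such that $B=E/(E\cap I)$ is nuclear and satisfies the UCT, and let $Y\subset I$ be countable. Then there is a projection $q\in I$ that commutes with $E$ and acts as a unit on $E\cap I$ and on $Y$.
\end{proposition}

\begin{proof}
We may assume that $s$ is infinite and, by (F1), that $B\ne0$. We are free to enlarge $E$ inside $E+I$, since this does not change $B$.

The composition $K_0(I)\to K_0(E+I)\to K_0(\Kw)$ is injective with pure image, and $K_1(I)=0$. Hence $K_1(E+I)\cong K_1(B)$, and
\[
0\to K_0(I)\to K_0(E+I)\to K_0(B)\to0
\]
is a pure extension. It splits by Lemma~\ref{lem:pure}. As $K_*(B)$ is countable, there is a separable algebra $E_1$ with $E\cup Y\subset E_1\subset E+I$ such that $K_*(E_1)\to K_*(B)$ has a homomorphic section.

We construct separable algebras $E_1\subset E_2\subset\cdots\subset E+I$. Given $E_j$, choose a nonzero projection $p_j\in I$ that acts as a unit on $E_j\cap I$. Choose a countable dense set $S_j\subset(\tilde E_j)_+$ containing $1$ and $S_{j-1}$. Let $y\in S_j$ and let $c$ be rational with $0<c<\|y+I\|$. For $c<c'<\|y+I\|$, the spectral subspaces for $(c',\infty)$ of a positive lift of $y$ have dimension at least $2\rk p_j$. So there is $v\in I$ with $v^*v=p_j$ and $p_jv=0$ whose range projection lies in the hereditary subalgebra generated by $(y-c)_+$. Let $E_{j+1}$ be generated by $E_j$, $p_j$, and one such $v$ for each pair $(y,c)$.

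Replace $E$ by $\overline{\bigcup_jE_j}$ and put $D=E\cap I$. The projections $p_j$ form an increasing approximate unit of $D$, and each is equivalent in $D$ to a projection orthogonal to it. So $D$ is stable by the Hjelmborg--R{\o}rdam criterion \cite{HR}.

Fix a pair $(y,c)$ as above. The range projections $f_j$ chosen for it at the successive stages are mutually orthogonal. They lie in $\overline{(y-c)_+D(y-c)_+}$ and satisfy
\[
f_j\sim p_j\ge\sum_{i<j}f_i .
\]
The hereditary subalgebra of $D$ that they generate is therefore full in $D$, and it is stable by the same criterion.

Now let $x\in\tilde E\setminus D$ be positive. Choose $(y,c)$ with $\|x-y\|<c<\|y+I\|$. By \cite[Lemma 2.2]{KR}, we have $(y-c)_+=w^*w$ for some $w\in x^{1/2}\tilde E$. The polar decomposition of $w$ gives an embedding of $\overline{(y-c)_+D(y-c)_+}$ into $\overline{xDx}$ that takes each projection to an equivalent one. Thus $\overline{xDx}$ contains a stable subalgebra that is full in $D$, and the extension $0\to D\to E\to B\to0$ is absorbing.

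Since $K_*(E)\to K_*(B)$ has a section, the class of this extension in $KK^1(B,D)$ is zero, by the UCT \cite{RS}. Let $\gamma$ be a faithful representation of $B$ of infinite multiplicity on a separable Hilbert space, with infinite-dimensional null space. Identify $D$ with $\K\otimes D$. By Kasparov's theorem \cite{Kas}, $\gamma\otimes1$ defines an absorbing trivial extension. The two extensions are therefore unitarily equivalent: there is a unitary $u\in M(D)$ such that each $x\in E$ acts on $D$ as $u(\gamma(x+D)\otimes1)u^*$ plus an element of $D$.

In particular the extension splits. So $B$ embeds in $\Kw$, and hence in a matrix ultraproduct. Being nuclear, $B$ is quasidiagonal by the Choi--Effros theorem and \cite{Voi91}. Thus there are finite rank projections $P_j\nearrow1$ that asymptotically commute with $\gamma(B)$. The projections $u(P_j\otimes p_j)u^*$ form an approximate unit of $D$ and asymptotically commute with $E$. The $\ep$-test now gives $q$.
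\end{proof}

\begin{corollary}\label{cor:cut}
Let $\f:A\to\Kw$ be a homomorphism, and let $r\ll t$ be scales such that $A/J_t^-(\f)$ satisfies the UCT. Then there is a projection $q\in I_t^-$ with $q\le\f(1)$ that commutes with $\f(A)$, such that $(1-q)\f$ vanishes on $J_t^-(\f)$ and $J_r^-(q\f)=J_r^-(\f)$.
\end{corollary}

\begin{proof}
Let $(a_j)$ be dense in $A_+$. For each $j$ and each rational $c$ with $0<c<\|\f(a_j)+I_r^-\|$, choose a subprojection $y$ of $p_c(\f(a_j))$ in $I_r\setminus I_r^-$. These projections form a countable set $Y\subset I_t^-$. Apply Proposition~\ref{prop:cut} to $\f(A)$ and $Y$. The resulting projection $q$ satisfies $y\,q\f(a_j)\,y\ge cy$, so $\|q\f(a_j)+I_r^-\|\ge c$. Hence $J_r^-(q\f)=J_r^-(\f)$. Finally replace $q$ by $q\f(1)$.
\end{proof}

\begin{definition}
Two homomorphisms $\f,\psi:A\to\Kw$ \emph{agree at scale $s$} if $J_s(\f)=J_s(\psi)$ and there is a unitary $u$ such that $u\f(a)u^*-\psi(a)\in I_s^-$ for all $a\in J_s(\f)$. In this case also $J_s^-(\f)=J_s^-(\psi)$.
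\end{definition}

\begin{lemma}\label{lem:agree}
Isospectral homomorphisms agree at every scale.
\end{lemma}

\begin{proof}
For $a\ge0$ the elements $\f(a)$ and $\psi(a)$ are conjugate, so $J_s(\f)=J_s(\psi)$. Let $b$ be a strictly positive element of this ideal. For $\ep>0$ let $D_\ep$ be the hereditary subalgebra generated by $(b-\ep)_+$; it is nuclear. By \eqref{eq:sp} there is a projection $p$ with $s\le\rk p=O(s)$ that acts as a unit on $\f(D_\ep)$ and on $\psi(D_\ep)$. The quotient $\mathcal M=p\Kw p/pI_s^-p$ is a tracial ultraproduct of matrix algebras.

Let $a\in D_\ep$ be self-adjoint. Take lifts of $\f(a)$ and $\psi(a)$ under a lift of $p$. After conjugation they differ by a null sequence of rank at most $2\rk p$. So the two induced maps $D_\ep\to\mathcal M$ have the same trace. They generate hyperfinite von Neumann algebras by Connes' theorem \cite{Con}, and therefore they are unitarily equivalent in $\mathcal M$. Unitaries of $\mathcal M$ lift to $p\Kw p$, so we obtain the required $u$ for $a\in D_\ep$. The union of the algebras $D_\ep$ is dense in $J_s(\f)$, and the $\ep$-test finishes the proof.
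\end{proof}

Agreement at scale $s$ concerns only an ideal of $A$, and holds only modulo $I_s^-$. We now upgrade it to an exact common summand defined on all of $A$.

\begin{proposition}\label{prop:split}
Suppose that $\f,\psi:A\to\Kw$ agree at scale $s$. Put $J=J_s(\f)$ and $J^-=J_s^-(\f)$, and assume that $A/J$ and $A/J^-$ satisfy the UCT. Then there are decompositions
\[
\f\cong\f'\oplus\sigma\oplus\f'',\qquad\psi\cong\psi'\oplus\sigma\oplus\psi''
\]
such that
\begin{enumerate}
\item $\f'$ and $\psi'$ vanish on $J$;
\item $\ker\sigma=J_s^-(\sigma)=J^-$;
\item $\f''$ and $\psi''$ take values in $I_s^-$.
\end{enumerate}
Given a scale $r_0\ll s$, one can also arrange that
\begin{enumerate}
\item[(4)] $J_r(\f'')=J_r(\f)$ and $J_r(\psi'')=J_r(\psi)$ for all scales $r\le r_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $x\equiv y$ for $x-y\in I_s^-$. After conjugating, we may assume that $\f(b)\equiv\psi(b)$ for $b\in J$. By Lemma~\ref{lem:gap} there is $t\gg s$ with $J_t^-(\f)=J_t^-(\psi)=J$. Corollary~\ref{cor:cut} gives a projection $q\in I_t^-$ with $q\le\f(1)$, commuting with $\f(A)$, such that $(1-q)\f$ vanishes on $J$ and $\theta=q\f$ satisfies $J_s^-(\theta)=J^-$.

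We claim that some $v\in\Kw$ satisfies
\begin{equation}\label{eq:v}
v=\psi(1)v,\qquad v^*\psi(a)v\equiv\theta(a)\ \ (a\in A),\qquad\psi(b)v=\psi(b)\ \ (b\in J).
\end{equation}
If $J=A$, take $v=\psi(1)$. Otherwise let $\lambda:A/J\to A$ be a ucp section, and let $e$ be a member of a quasicentral approximate unit of $J$. The cp map
\[
\kappa(a)=\theta\big((1-e)^{1/2}\lambda(a+J)(1-e)^{1/2}\big)
\]
vanishes on $J$ and takes values in $I_t^-$. By Lemma~\ref{lem:abs}, applied to $\psi$ at the scale $t$, there is $w=\psi(1)w$ with $w^*\psi(\cdot)w=\kappa$. In particular $\psi(J)w=0$. Put $v_e=\psi(e^{1/2})+w$. For $a\in A$ and $b\in J$ we have
\begin{align*}
v_e^*\psi(a)v_e&=\psi(e^{1/2}ae^{1/2})+\kappa(a)\\
&\equiv\theta\big(e^{1/2}ae^{1/2}+(1-e)^{1/2}\lambda(a+J)(1-e)^{1/2}\big),\\
\psi(b)v_e&=\psi(be^{1/2}).
\end{align*}
Along the approximate unit the right sides converge to $\theta(a)$ and $\psi(b)$. The $\ep$-test proves the claim.

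Since $\theta$ is multiplicative, \eqref{eq:v} gives $\psi(a)v\equiv v\theta(a)$. Taking polar decompositions coordinatewise, write $v=U|v|$ with $U$ unitary. Then $|v|\equiv q$, and so $U^*\psi(a)v\equiv\theta(a)$. Put $\psi_1=U^*\psi(\cdot)U$. For $b\in J$, the last equation of \eqref{eq:v} gives $\psi_1(b)\equiv\theta(b)U$. Hence
\begin{equation}\label{eq:cong}
\psi_1(a)q\equiv q\psi_1(a)\equiv\theta(a)\quad(a\in A),\qquad(1-q)\psi_1(b)\equiv0\quad(b\in J).
\end{equation}
Conversely, if $(1-q)\psi_1(a)\equiv0$, then $\psi_1(a)\in I_t^-$ and so $a\in J$.

Let $E$ be the $C^*$-algebra generated by $\psi_1(A)$ and $\theta(A)$. It contains $q$, and we have just seen that
\[
E/(E\cap I_s^-)\cong A/J^-\oplus A/J .
\]
Proposition~\ref{prop:cut} gives a projection $p\in I_s^-$ that commutes with $E$ and acts as a unit on $E\cap I_s^-$. After multiplication by $1-p$, the congruences \eqref{eq:cong} become equalities. Therefore (1)--(3) hold for
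\begin{gather*}
\sigma=(1-p)\theta=(1-p)q\psi_1,\\
\f'=(1-q)\f,\quad\f''=p\theta,\quad\psi'=(1-p)(1-q)\psi_1,\quad\psi''=p\psi_1 .
\end{gather*}

For (4), choose $r_1$ with $r_0\ll r_1\ll s$. By Corollary~\ref{cor:cut}, $\sigma$ has a summand $\sigma_0$ with values in $I_s^-$ and with $J_{r_1}^-(\sigma_0)=J_{r_1}^-(\sigma)=J^-$. Remove $\sigma_0$ from $\sigma$ and add it to both $\f''$ and $\psi''$. This preserves (1)--(3). For $r\le r_0$, both $J_r(\f'')$ and $J_r(\f)$ are now contained in $J^-$. On $J^-$ the maps $\f$ and $\f''$ are conjugate, so $J_r(\f'')=J_r(\f)$. The same argument applies to $\psi$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

So far isospectrality has been used only through traces. The next lemma extracts the index information that it also contains.

\begin{lemma}\label{lem:index}
Let $\f,\psi:A\to Q$ be isospectral, and suppose that
\[
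\f\cong\Phi\oplus\sigma\oplus\f'',\qquad\psi\cong\Psi\oplus\sigma\oplus\psi'',
\]
where $\Phi,\Psi$ vanish on $J=J_s(\f)$ and $\f'',\psi''$ take values in $I_s^-$. Then $\Phi_*(x)-\Psi_*(x)\ll s$ for every $x\in K_0(A/J)$.
\end{lemma}

\begin{proof}
We may assume that $x$ is the class of a projection in $M_l(A/J)$. Lift this projection to a positive contraction $h\in M_l(A)$. Then $\Phi(h)$ and $\Psi(h)$ are projections of ranks $\Phi_*(x)$ and $\Psi_*(x)$. Put $n(c)=\rk p_c(\sigma(h))$, and let $r\ll s$ bound the ranks of $\f''(1_l)$ and $\psi''(1_l)$. Since $\f(h)$ and $\psi(h)$ are conjugate, counting eigenvalues gives
\[
\Phi_*(x)+n(c')\le\Psi_*(x)+n(c)+r\qquad(0<c<c'<1).
\]
The same inequality holds with $\Phi$ and $\Psi$ exchanged. Hence
\[
|\Phi_*(x)-\Psi_*(x)|\le n(c)-n(c')+r .
\]

Since $h-h^2\in M_l(J)$, we have $\sigma(h-h^2)\in I_s$. So $n(\frac13)-n(\frac23)\le Ms$ for some $M\in\N$. Divide $[\frac13,\frac23]$ into $N$ intervals. One of them, say $[c,c']$, satisfies $n(c)-n(c')\le Ms/N$. As $N$ is arbitrary, the lemma follows.
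\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Conditions (1) and (2) are clearly necessary. Isospectral maps agree on $K_0(A/\ker\f)$. If $K_1(A/\ker\f)$ is torsion-free, this group surjects onto $K_0(A/\ker\f;\Z/m)$, which proves the last assertion.

Now assume (1) and (2). After passing to $A/\ker\f$ we may assume that both maps are injective. By hypothesis, all the quotients $A/J_s(\f)$ and $A/J_s^-(\f)$ satisfy the UCT. Fix a finite set $F\subset A$ and $\ep>0$, and take $G$ and $\eta$ from Proposition~\ref{prop:stable}. We will show that $\f\approx_{F,\ep}\psi$. The $\ep$-test then gives a unitary that conjugates $\f$ to $\psi$. It commutes with $1_Q$, so its compression to $Q$ is the required unitary.

\medskip
\emph{Step 1: the choice of scales.} Consider the finite set consisting of $1$, $\rk 1_Q$, and the nonzero numbers
\[
\rk p_{j\eta}(|\f(a)|),\qquad a\in G,\quad 1\le j\le\|a\|/\eta .
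\]
Identify $r$ with $r'$ when $r=O(r')$ and $r'=O(r)$. Let $s_1\gg s_2\gg\dots\gg s_\ell=1$ represent the resulting classes. Put $J_i=J_{s_i}(\f)$ and $J_i^-=J_{s_i}^-(\f)$. Since $s_1$ is in the class of $\rk1_Q$, we have
\[
A=J_1\supsetneq J_1^-\supset J_2\supset J_2^-\supset\dots\supset J_\ell\supset J_\ell^-=0 .
\]

The ideals $J_i^-$ and $J_{i+1}$ are $(G,\eta)$-close. Otherwise
\[
\|a+J_i^-\|<j\eta<\|a+J_{i+1}\|
\]
for some $a\in G$ and some $j\ge1$. Then \eqref{eq:sp} gives $s_{i+1}\ll\rk p_{j\eta}(|\f(a)|)\ll s_i$, contrary to the choice of the scales.

\medskip
\emph{Step 2: the decomposition.} Put $\f^{(0)}=\f$ and $\psi^{(0)}=\psi$. For $i=1,\dots,\ell$ we construct decompositions
\[
\f^{(i-1)}\cong\f_i\oplus\sigma_i\oplus\f^{(i)},\qquad\psi^{(i-1)}\cong\psi_i\oplus\sigma_i\oplus\psi^{(i)}
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\f_i$ and $\psi_i$ vanish on $J_i$ and have the same $K$-theory on $A/J_i$.
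\item[(b)] $\ker\sigma_i=J_{s_i}^-(\sigma_i)=J_i^-$.
\item[(c)] $\f^{(i)}$ and $\psi^{(i)}$ take values in $I_{s_i}^-$.
\item[(d)] If $i<\ell$, then $J_r(\f^{(i)})=J_r(\psi^{(i)})=J_r(\f)$ for all scales $r\le s_{i+1}$.
\end{enumerate}

Suppose that this has been done for the indices less than $i$. The summands split off so far vanish on $J_i$. So on $J_i$ the maps $\f^{(i-1)}$ and $\psi^{(i-1)}$ are conjugate to $\f$ and $\psi$ respectively. By (d) and Lemma~\ref{lem:agree} they agree at scale $s_i$, and the associated ideals are $J_i$ and $J_i^-$. Apply Proposition~\ref{prop:split} to them, with $r_0=s_{i+1}$ if $i<\ell$. This gives $\f',\psi',\sigma,\f'',\psi''$. The homomorphisms
\[
\Phi=\f'\oplus\bigoplus_{j<i}(\f_j\oplus\sigma_j),\qquad\Psi=\psi'\oplus\bigoplus_{j<i}(\psi_j\oplus\sigma_j)
\]
vanish on $J_i$. By (a), $\Phi_*-\Psi_*=\f'_*-\psi'_*$ on the $K$-groups of $A/J_i$. Lemma~\ref{lem:index} therefore gives
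\begin{equation}\label{eq:small}
\f'_*(x)-\psi'_*(x)\ll s_i,\qquad x\in K_0(A/J_i).
\end{equation}

Suppose first that $i<\ell$, so that $s_i$ is infinite. By Lemma~\ref{lem:correct} there are homomorphisms $\alpha,\beta:A/J_i\to I_{s_i}^-$ such that $\f'\oplus\alpha$ and $\psi'\oplus\beta$ have the same $K$-theory on $A/J_i$. By Lemma~\ref{lem:abs} we can write $\sigma\cong\alpha\oplus\beta\oplus\sigma_i$. Put
\[
\f_i=\f'\oplus\alpha,\quad\psi_i=\psi'\oplus\beta,\quad\f^{(i)}=\f''\oplus\beta,\quad\psi^{(i)}=\psi''\oplus\alpha .
\]
Properties (a)--(c) are immediate. Property (d) follows from Proposition~\ref{prop:split}(4), because $\alpha$ and $\beta$ vanish on $J_i\supset J_r(\f)$.

Suppose now that $i=\ell$. Then $\f''=\psi''=0$, and \eqref{eq:small} says that $\f'_*=\psi'_*$ on $K_0(A/J_\ell)$. The ideal $J_\ell$ embeds in $I_1$, which is the algebra of compact operators on a Hilbert space. So $J_\ell$ is a direct sum of elementary $C^*$-algebras, and $K_1(J_\ell;\Z/m)=0$. It follows that
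\[
K_0(A;\Z/m)\to K_0(A/J_\ell;\Z/m)
\]
is surjective. Since $\f\cong\Phi\oplus\sigma$ and $\psi\cong\Psi\oplus\sigma$, condition (2) shows that $\f'_*=\psi'_*$ on $K_0(A/J_\ell;\Z/m)$. We put $\f_\ell=\f'$, $\psi_\ell=\psi'$, $\sigma_\ell=\sigma$ and $\f^{(\ell)}=\psi^{(\ell)}=0$.

\medskip
\emph{Step 3: the conclusion.} Since $J_1=A$, we have $\f_1=\psi_1=0$. Thus
\[
\f\cong\sigma_\ell\oplus\bigoplus_{i=1}^{\ell-1}(\f_{i+1}\oplus\sigma_i),\qquad\psi\cong\sigma_\ell\oplus\bigoplus_{i=1}^{\ell-1}(\psi_{i+1}\oplus\sigma_i).
\]
By (c), $\f_{i+1}$ and $\psi_{i+1}$ take values in $I_{s_i}^-$. By (a), (b) and Step 1, Proposition~\ref{prop:stable} applies with $J=J_{i+1}$, $J'=J_i^-$, $s=s_i$ and $\theta=\sigma_i$. It gives
\[
\f_{i+1}\oplus\sigma_i\approx_{F,\ep}\psi_{i+1}\oplus\sigma_i .
\]
These approximations take place on mutually orthogonal summands, so their errors do not add up. Hence $\f\approx_{F,\ep}\psi$.
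\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The algebra $C^*(\G)$ is nuclear, and the examples are covered by Proposition~\ref{prop:uct}.

(1) Enumerate $\G=\{g_j\}$. The two sequences are equivalent exactly when
\[
\inf_{u\in U(k_n)}\sum_j2^{-j}\|u\rho_n(g_j)u^*-\rho_n'(g_j)\|\longrightarrow0,
\]
that is, when $\rho_\omega$ and $\rho'_\omega$ are unitarily equivalent for every $\omega$. By Weyl's inequality, isospectrality can be tested on a dense set of self-adjoint matrices. So (1) follows from Theorem~\ref{thm:main}.

(2) Suppose that the assertion fails for $F$ and $\ep$. Take finite sets $S_n\nearrow\G$. Take increasing finite sets $\mathcal H_n$ of self-adjoint matrices over $\C\G$ whose union is dense in the self-adjoint part of each $M_l(C^*(\G))$. Choose a counterexample $\rho_n,\rho'_n$ for $N=n!$, $\delta=1/n$, $S_n$ and $\mathcal H_n$. The sequences $\rho_n^{\oplus n!}$ and $(\rho_n')^{\oplus n!}$ define isospectral homomorphisms. By \eqref{eq:sharp}, both induce zero on the groups in Theorem~\ref{thm:main}(2). So they are unitarily equivalent, a contradiction.
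\end{proof}

\section{Approximation by commuting matrices}\label{sec:comm}

To prove Theorem~\ref{thm:comm} we need genuine representations with the correct eigenvalue counts. The counts must be correct at all scales at once, so it is not enough to approximate a measure. We use submodularity instead.

A \emph{segment} is a nonempty downward closed subset of $\Zw$. Segments are totally ordered by inclusion, and they are added as sets. We identify $r\in\Zw$ with the segment $\{t:t\le r\}$. The next lemma adapts to segments the existence of integer points in the base of a polymatroid \cite{Edm}.

\begin{lemma}\label{lem:poly}
Let $\mu$ be an increasing function from the subsets of $\{1,\dots,N\}$ to segments. Suppose that $\mu(\emptyset)=0$, that $\mu(\{1,\dots,N\})=k\in\Zw$, and that
\[
\mu(S\cup T)+\mu(S\cap T)\le\mu(S)+\mu(T)
\]
for all $S,T$. Then there are $m_1,\dots,m_N\ge0$ in $\Zw$ with sum $k$ such that $\sum_{i\in S}m_i\le\mu(S)$ for every $S$.
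\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=1$ being trivial. Let $R=\{2,\dots,N\}$. Since $k\le\mu(\{1\})+\mu(R)$, there is $m_1\in\Zw$ with $m_1\le\mu(\{1\})$ and $k-m_1\le\mu(R)$. As $\mu(R)\le k$, we have $m_1\ge0$. For $S\subset R$ put
\[
\mu'(S)=\min\big\{\mu(S),\ \mu(S\cup\{1\})-m_1\big\}.
\]
Then $\mu'$ is increasing, $\mu'(\emptyset)=0$ and $\mu'(R)=k-m_1$. It is also submodular: apply the inequality for $\mu$ to the sets $S$ or $S\cup\{1\}$, and $T$ or $T\cup\{1\}$, at which the two minima are attained. The inductive hypothesis for $\mu'$ gives $m_2,\dots,m_N$.
\end{proof}

\begin{proposition}\label{prop:discrete}
For every unital homomorphism $\f:C(X)\to Q$ there is a unital homomorphism $\pi:C(X)\to Q$ that lifts to representations, such that $\pi(f)$ is unitarily equivalent to $\f(f)$ for every real $f\in C(X)$.
\end{proposition}

\begin{proof}
For positive $x\in\Kw$, let $\nu(x)$ be the segment generated by the ranks of the projections that are Cuntz subequivalent to $x$. It is also the segment generated by the numbers $\rk p_c(x)$, $c>0$. So $\nu$ is monotone for Cuntz subequivalence and additive for direct sums. For an open set $U\subset X$ put $\nu(U)=\nu(\f(f))$, where $f\ge0$ is any function with $U=\{f>0\}$. The identity
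\[
\begin{pmatrix}1&1\\-g&f\end{pmatrix}\begin{pmatrix}f&0\\0&g\end{pmatrix}\begin{pmatrix}1&-g\\1&f\end{pmatrix}=\begin{pmatrix}f+g&0\\0&fg(f+g)\end{pmatrix}
\]
shows that $\nu(U\cup V)+\nu(U\cap V)\le\nu(U)+\nu(V)$.

Let $\mathcal F=-\mathcal F$ be a finite set of real functions and let $\ep>0$. Cover $X$ by nonempty open sets $U_1,\dots,U_N$ on which each $f\in\mathcal F$ oscillates by less than $\ep$, and choose $x_i\in U_i$. Apply Lemma~\ref{lem:poly} to $\mu(S)=\nu(\bigcup_{i\in S}U_i)$, with $k=(k_n)$. Write $m_i=(m_{i,n})$, and let $\pi_n$ be the $k_n$-dimensional representation in which $\ev_{x_i}$ has multiplicity $m_{i,n}$.

Let $f\in\mathcal F$, and let $(y_n)$ be a Hermitian lift of $\f(f)$. Let $c$ be one of the values $f(x_i)$, and put $S=\{i:f(x_i)\ge c\}$. Then $\bigcup_{i\in S}U_i\subset\{f>c-\ep\}$. So, for $\omega$-almost all $n$, the number of eigenvalues of $\pi_n(f)$ in $[c,\infty)$ is at most the number of eigenvalues of $y_n$ in $(c-\ep,\infty)$. Hence $\lambda_j(\pi_n(f))\le\lambda_j(y_n)+\ep$ for all $j$. Using $-f$ as well, we get
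\[
\lim_\omega d_{\rm sp}(\pi_n(f),y_n)\le\ep .
\]
The $\ep$-test finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
A finite-dimensional representation of $C(X)$ is a sum of point evaluations. It therefore gives $h$ and $h^\Delta$ the same eigenvalues, and it annihilates $\widetilde K^0(X;\Z/m)$. So both conditions are necessary.

Conversely, assume (1) and (2), and take $\pi$ from Proposition~\ref{prop:discrete}. Since $h^\Delta$ is diagonal, each of the elements
\[
\f(h),\quad\f(h^\Delta),\quad\pi(h^\Delta),\quad\pi(h)
\]
is unitarily equivalent to the next. Thus $\f$ and $\pi$ are isospectral.

The value of a class $y\in K_0(C(X);\Z/m)$ at a point is a locally constant function $X\to\Z/m$. So $y=y_0+y_1$, where $y_0$ is the reduction of an integer combination of projections in $C(X)$, and $y_1\in\widetilde K^0(X;\Z/m)$. The maps $\f_*$ and $\pi_*$ agree on $y_0$ by isospectrality, and both vanish on $y_1$. By Theorem~\ref{thm:main}, $\f$ is unitarily equivalent to $\pi$. Since unitaries of $Q$ lift, so does $\f$.
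\end{proof}

\section{Examples of almost representations separated by the invariants}\label{sec:ex}

Voiculescu's unitaries define a homomorphism $C(\T^2)\to\prod_\omega M_n$. Composing it with the pullback along a degree one map $\T^2\to S^2$, we obtain a homomorphism $\beta:C(S^2)\to\prod_\omega M_n$. With a suitable orientation, $\beta$ sends the Bott projection $b\in M_2(C(S^2))$ to a projection of rank $n+1$; see \cite{Lor}. The transpose $\beta^t$ is again a homomorphism. It sends $b$ to a projection of rank $n-1$, because $[b]+[\bar b]=2[1]$. In both examples below, direct sums are taken coordinatewise.

\begin{example}\label{ex:spec}
Traces and $K$-theory do not suffice for $\Z^3$. Embed $S^2$ in $\T^3$ as the boundary of a ball, and regard $\beta$ as a map on $C(\T^3)$. Let $\pi_n$ be the sum of the evaluations at the first $\lfloor\sqrt n\rfloor$ terms of a dense sequence in $\T^3$. Put
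\[
\f=\beta^{\oplus n}\oplus\pi,\qquad\psi=\f^t .
\]
Both maps are injective, and $\f(f)$ is conjugate to $\psi(f)$ for every real function $f$. Since $S^2\to\T^3$ is null-homotopic, both maps vanish on reduced $K$-theory with any coefficients.

Extend $b$ to a positive contraction $h\in M_2(C(\T^3))$. Up to errors of at most $2\sqrt n$, the numbers of eigenvalues above a fixed $c\in(0,1)$ of $\f(h)$, $\f(h^\Delta)$ and $\psi(h)$ are $n^2+n$, $n^2$ and $n^2-n$. So $\f$ is not equivalent to $\psi$. Moreover, $\f$ satisfies condition (2) of Theorem~\ref{thm:comm} but not condition (1).
\end{example}

\begin{example}
Spectra alone do not suffice for $\Z^5$. Let $X=S^2\cup_2e^3$ be the suspension of the real projective plane, embedded in a ball in $\T^5$. Regard $\beta$ as a map on $C(X)$. Let $\pi_n$ be the sum of the evaluations at the first $n$ terms of a dense sequence in $X$, each with multiplicity $n^2$. For a point $x\in X$ put
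\[
\f=\beta\oplus\pi,\qquad\psi=\ev_x^{\oplus n}\oplus\,\pi .
\]

We have $\widetilde K^0(X)=0$ and $K^1(X)=\Z/2$. So all the groups $\widetilde K^0(X;\Z/m)$ are annihilated by $2$, and $\beta\oplus\beta$ and $\ev_x^{\oplus2n}$ have the same $K$-theory on $C(X)$. Proposition~\ref{prop:stable}, with $s=(n^2)$ and $J=J'=0$, and the $\ep$-test give $\f\oplus\f\cong\psi\oplus\psi$. In particular $\f$ and $\psi$ are isospectral.

On the other hand, the restriction $\widetilde K^0(X;\Z/2)\to\widetilde K^0(S^2;\Z/2)$ is surjective. So $\f$ satisfies condition (1) of Theorem~\ref{thm:comm} but not condition (2). This gives five almost commuting unitaries that are not close to commuting ones, although their doubles are. In particular, the multiple $N$ in Corollary~\ref{cor:groups}(2) cannot be omitted in general. For a related torsion phenomenon in the stable theory, see \cite{Wil}.
\end{example}

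\appendix

\section{The UCT hypothesis for nilpotent groups}

For irreducible representations of finitely generated nilpotent groups, the UCT was proved by Eckhardt and Gillaspy \cite{EG}. Corollary~\ref{cor:groups} requires it for all representations, and we derive this from three known facts.

\begin{enumerate}
\item[(i)] If $\G$ is finitely generated and nilpotent, then every primitive ideal of $C^*(\G)$ is maximal \cite{MR}.
\item[(ii)] If $\tau$ is an extreme trace of such a group and $\tau(g)\ne1$ for all $g\ne1$, then $\tau$ vanishes on the infinite conjugacy classes \cite{Howe,CM}.
\item[(iii)] A twisted crossed product of a separable type I $C^*$-algebra by a countable amenable group satisfies the UCT. This follows from \cite{HK} and \cite[Section 9]{MN} by the stabilization trick of \cite{PR}.
\end{enumerate}

\begin{proposition}\label{prop:uct}
If $\G$ is countable and either nilpotent or virtually abelian, then every quotient of $C^*(\G)$ satisfies the UCT.
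\end{proposition}

\begin{proof}
In the virtually abelian case the quotients are of type I. For separable nuclear algebras the UCT is preserved by inductive limits and by extensions. So we may assume that $\G$ is finitely generated and nilpotent. By Zorn's lemma it then suffices to find a nonzero ideal satisfying the UCT in each nonzero quotient $B$ of $C^*(\G)$.

Subgroups of $\G$ satisfy the ascending chain condition. Choose a nonzero ideal $K\subset B$ for which the kernel of $\G\to U(M(K))$ is maximal. Replace $\G$ and $B$ by their images in $M(K)$. Then no $g\ne1$ acts as the identity on a nonzero ideal of $B$. So the closed sets $\{P:g-1\in P\}$, $g\ne1$, are nowhere dense in the Baire space $\operatorname{Prim}B$. Hence the set $\mathcal P$ of primitive ideals that lie in none of them is dense.

Let $N$ be the union of the finite conjugacy classes of $\G$. It is a virtually abelian normal subgroup, so its image generates a type I subalgebra $C\subset B$. Let $\mathbb E:C^*(\G)\to C^*(N)$ be the canonical expectation, and regard $P\in\mathcal P$ as an ideal of $C^*(\G)$. Since $\G$ is amenable, $C^*(\G)/P$ has an extreme tracial state $\tau$. It is faithful by (i), and $\tau=\tau\circ\mathbb E$ by (ii). Thus
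\[
P=\{x:\mathbb E(x^*x)\in P\}.
\]
The same identity holds for $\bigcap\mathcal P=\ker(C^*(\G)\to B)$. Since $\G/N$ is amenable, each of these ideals is generated by its intersection with $C^*(N)$. In particular, $B$ is a twisted crossed product of $C$ by $\G/N$.

Now work in $B$, and choose $P\in\mathcal P$ with $K\not\subset P$. By (i), $K+P=B$. An approximate unit of $P\cap C$ is also an approximate unit of $P$, so there is a positive contraction $e\in P\cap C$ with $\|1-e+K\|<\frac12$. The element $(\frac12-e)_+$ then lies in $K\cap C$, and it is nonzero modulo $P$. The ideal of $B$ generated by $K\cap C$ is therefore a nonzero ideal of $K$. It is a twisted crossed product of $K\cap C$ by $\G/N$, so it satisfies the UCT by (iii).
\end{proof}

\end{document}
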